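\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[text={6in,8in},centering]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\p}{\partial}
\newcommand{\obs}{\mathrm{obs}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[H\"older stability under geometric control]{H\"older Stability for Hyperbolic Inverse Problems under Geometric Control Alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

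\begin{document}

\begin{abstract}
We prove that a Riemannian metric and a potential on a closed manifold depend H\"older continuously, with any exponent less than one, on wave measurements made in an open set satisfying the geometric control condition. Nothing is assumed about conjugate points, convex foliations, or the geodesic ray transform. In particular, every smooth nontrapping sound speed in a Euclidean domain of dimension at least two is determined with H\"older stability by the hyperbolic Dirichlet-to-Neumann map.

The proof carries a transplantation argument of Feizmohammadi and Krupchyk over to the linearized problem with distributional coefficients. It combines this with the observation that, in backscattering, multipathing can only mix a given frequency of the medium with strictly lower ones.
\end{abstract}

\maketitle

\section{Introduction}

Waves that are generated and recorded in one part of a Riemannian manifold determine the whole manifold. This is the outcome of the boundary control method of Belishev and Kurylev \cite{Bel,BK}, which rests on Tataru's unique continuation theorem \cite{Tat}. The stability of the determination is much less understood. In an arbitrary geometry the available estimates are doubly logarithmic \cite{BKL,BILL}. H\"older estimates are known when the measurements can be reduced to travel times, or to integrals along geodesics, and that geometric problem can be solved stably.

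Caustics obstruct this reduction. On surfaces, for example, conjugate points destroy the stability of the geodesic ray transform \cite{MSU}. They do no harm to the observation of waves in a known medium, for which it is enough that every ray be seen \cite{BLR}. This contrast suggests the following question.
\begin{itemize}
\item[{\bf (Q)}] {\it If every geodesic passes through the observation region, is the medium determined with H\"older stability by the waves measured there, whatever its caustics?}
\end{itemize}
Theorems~\ref{thm_main} and~\ref{thm_DN} answer {\bf (Q)} affirmatively.

Our starting point is a device used by Feizmohammadi and Krupchyk \cite{FK}, following their work with Uhlmann \cite{FKU}, to dispense with norming constants in inverse spectral problems. They transplant an eigenfunction expansion from one operator to the other, and an observability estimate makes the new series converge. They then identify the transplanted function by applying finite speed of propagation to the first wave equation and Tataru's theorem to the second. The argument needs no identity between norms. It therefore survives linearization, where such identities no longer provide bounds, and it survives the passage to very rough perturbations. Both features are needed for {\bf (Q)}.

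\subsection{Stability results}

Let $M$ be a smooth closed connected manifold of dimension $n\ge2$, let $O\subset M$ be open and nonempty, and let $T>0$. A \emph{medium} is a pair $m=(g,V)$ consisting of a smooth Riemannian metric and a smooth real potential. We write $C_m(t)f$ for the solution of
\[
(\p_t^2-\Delta_g+V)u=0,\qquad u|_{t=0}=f,\qquad \p_tu|_{t=0}=0.
\]
The data are the restrictions of these solutions to $[0,T]\times O$, for $f\in C_0^\infty(O)$. By Duhamel's formula they are equivalent to the local source-to-solution map. For two media that agree on $O$, and for $N\in\N$, we set
\[
\delta_N(m_1,m_2)=\sup\Big|\int_O\big(C_{m_1}(t)f-C_{m_2}(t)f\big)f'\,dV_{g_1}\Big|.
\]
The supremum is over $t\in[0,T]$ and $f,f'\in C_0^\infty(O)$ with $C^N$ norms at most one. A larger $N$ gives a weaker measure of the discrepancy.

\begin{definition}
The pair $(O,T)$ satisfies the \emph{geometric control condition} (GCC) for $g$ if each unit speed geodesic of $g$ lies in $O$ at some time in $(0,T)$.
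\end{definition}

As is usual for conditional stability, we fix an a priori class of media.
\begin{itemize}
\item[{\bf (H)}] $\mathcal M$ is a set of media that is compact in the $C^\infty$ topology, and $\mathcal M_1\subset\mathcal M$ is a closed subset such that $(O,T)$ satisfies GCC for all metrics in $\mathcal M_1$.
\end{itemize}

\begin{theorem}\label{thm_main}
Assume {\bf (H)}. Let $N,l\in\N$, $\nu\in(0,1)$, and let $K\subset O$ be compact. There is $C>0$ with the following property. If $m_1=(g_1,V_1)\in\mathcal M_1$ and $m_2=(g_2,V_2)\in\mathcal M$ agree on $O$, then there is a smooth diffeomorphism $\Phi$ of $M$, equal to the identity on $K$, such that
\begin{equation}\label{eq_main}
\|\Phi^*g_2-g_1\|_{C^l(M)}+\|\Phi^*V_2-V_1\|_{C^l(M)}\le C\,\delta_N(m_1,m_2)^\nu.
\end{equation}
If $g_2$ is conformal to $g_1$, one can take $\Phi=\Id$.
\end{theorem}

\begin{remark}
GCC is imposed only on the first medium, and the two media are not assumed to be close. The measurement time is the control time itself. The case $g_1=g_2$ gives H\"older stability for the potential.
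\end{remark}

\begin{remark}
The constant $C$ comes from a compactness argument and is not explicit. We do not claim that GCC is necessary for \eqref{eq_main}, and we obtain no estimate when it fails.
\end{remark}

Our second result concerns boundary measurements. Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain with smooth boundary, and let $c$ be a smooth positive function. For a smooth $\varphi$ on $[0,T]\times\p\Omega$ that vanishes near $t=0$, let $\Lambda_c\varphi$ be the normal derivative of the solution of
\[
\p_t^2u=c^2\Delta u\ \text{ in }(0,T)\times\Omega,\qquad u|_{(0,T)\times\p\Omega}=\varphi,\qquad u=0\ \text{ near }t=0.
\]
Let $\|\Lambda_{c_1}-\Lambda_{c_2}\|_N$ be the supremum of $|\int_0^T\int_{\p\Omega}(\Lambda_{c_1}\varphi-\Lambda_{c_2}\varphi)\varphi'|$ over all such $\varphi$ and all smooth $\varphi'$ vanishing near $t=T$, both with $C^N$ norm at most one.

\begin{theorem}\label{thm_DN}
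Let $\mathcal C$ be a $C^\infty$-compact set of positive functions on $\R^n$ that equal $1$ outside $\Omega$. Let $\mathcal C_1\subset\mathcal C$ be closed, and suppose that for $c\in\mathcal C_1$ no unit speed geodesic of $c^{-2}dx^2$ stays in $\overline\Omega$ throughout $(0,T)$. Then for all $N,l\in\N$ and $\nu\in(0,1)$ there is $C>0$ such that
\[
\|c_1-c_2\|_{C^l(\overline\Omega)}\le C\,\|\Lambda_{c_1}-\Lambda_{c_2}\|_N^\nu,\qquad c_1\in\mathcal C_1,\ c_2\in\mathcal C.
\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm_DN} covers nontrapping speeds in the plane with conjugate points. For these speeds the linearized travel time problem is unstable \cite{MSU}, while the full wave data are stable.
\end{remark}

We now outline the proof. It has two linear ingredients.

The first is an estimate modulo a compact term, Proposition~\ref{prop_high}. Two waves of frequency $r$ that travel in opposite directions along a geodesic probe the perturbation at frequency $2r$ at the point where they meet. In the presence of multipathing they may meet again elsewhere. A second head-on meeting would close up the geodesic before it reaches $O$, which GCC forbids. Every later meeting therefore probes a frequency at most $(2-e)r$, with a fixed $e>0$. Such contributions can be absorbed in a Sobolev norm of sufficiently negative order.

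The price is that the linearized problem must be solved for perturbations that are merely distributions. This is the second ingredient, Proposition~\ref{prop_inj}. We construct the infinitesimal version of the transplantation of \cite{FK}, and show by finite speed of propagation and unique continuation that it is a vector field.

\subsection{Previous literature on {\bf (Q)}}

H\"older stability for a potential in Euclidean space goes back to Sun \cite{Sun}. Stefanov and Uhlmann proved it for metrics near the Euclidean one \cite{SU98} and near generic simple metrics \cite{SU05}. Bellassoued and Dos Santos Ferreira \cite{BD} and Montalto \cite{Mon} treated conformal factors and lower order terms in simple geometries.

The closest earlier works allow some caustics. Bao and Zhang \cite{BZ} obtained local results for speeds whose caustics obey a fold regularity condition. Stefanov, Uhlmann and Vasy \cite{SUV} proved H\"older stability for a conformal factor in dimensions $n\ge3$ under a convex foliation condition. Both works pass through the scattering relation, which is also the intermediate object in the recent high frequency work \cite{CKSU}. Under an observability assumption, Liu and Oksanen \cite{LO} proved Lipschitz stability for the low frequency part of a sound speed. Linearized versions of the boundary control method are studied in \cite{OYY,YY}. To our knowledge, H\"older stability under GCC alone was not known, even for a potential on a known manifold.

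Several of our tools have a history. Exact controllability was used in place of self-ad\-joint\-ness by Kurylev and Lassas \cite{KL}. The preservation of domains of influence is at the heart of the boundary control method \cite{KKL}. Ylinen \cite{Yl} has recently taken the matching of non-normalized eigenfunctions further, for disjoint sources and receivers. The recovery of singularities from single scattering, and the artifacts caused by multipathing, are studied in \cite{Bey,NS,Sto}; we have not seen the ordering of these artifacts by frequency used before. The passage from a linear estimate with loss of derivatives to a H\"older estimate follows Stefanov and Uhlmann \cite{SU09}. Our gauge is a variant of the one in \cite{CDS}.

\subsection{Organization of the paper}
Section~\ref{sec_inj} solves the linearized problem by transplantation. Section~\ref{sec_high} proves the backscattering estimate. Theorems~\ref{thm_main} and~\ref{thm_DN} are proved in Section~\ref{sec_proofs}. The Appendix contains two auxiliary lemmas.

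\section{Transplantation for the linearized problem}\label{sec_inj}

Fix a medium $m_0=(g_0,V_0)$ for which $(O,T)$ satisfies GCC, and a compact set $K\subset O$. By compactness of the unit sphere bundle, there are open sets $O_2\Subset O_1\Subset O$ with $K\subset O_1$, and a number $\tau<T/2$, such that
\begin{itemize}
\item[{\bf (G)}] each unit speed geodesic lies in $O_2$ at some time in $(-\tau,\tau)$.
\end{itemize}
Property {\bf (G)} persists for all metrics that are $C^2$ close to $g_0$.

We work in the fixed space $L^2(M,d\mu)$, $d\mu=dV_{g_0}$, with inner product $\langle\cdot,\cdot\rangle$ and divergence $\dv$. If $dV_g=\varrho\,d\mu$, the medium $(g,V)$ is represented by the real symmetric operator
\[
P=\varrho^{1/2}(-\Delta_g+V)\varrho^{-1/2}=-\dv(g^{-1}d\,\cdot\,)+q.
\]
Here $q-V$ is a smooth function of the $2$-jet of $g$. We write $C(t)=\cos(t\sqrt P)$ and $S(t)=\int_0^tC(s)\,ds$. Let $B=\psi(P)$, where $\psi$ is smooth and real with $\psi(\lambda)=\sqrt\lambda$ for $\lambda\ge1$, and put $U(t)=e^{-itB}$. Then $B$ is a first order pseudodifferential operator with principal symbol $|\xi|_g$. The operators $P-B^2$ and $2C(t)-U(t)-U(-t)$ are smoothing.

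A \emph{perturbation} is an operator
\[
Q=-\dv(a\,d\,\cdot\,)+b:C^\infty(M)\to\mathcal D'(M),
\]
where $a$ is a real symmetric contravariant $2$-tensor and $b$ is a real function, both possibly distributions. We set $\|Q\|_s=\|a\|_{H^s}+\|b\|_{H^{s-2}}$. The derivative of $C(t)$ in the direction $Q$ is the symmetric operator
\[
\dot C(t)=-\int_0^tS(t-s)QC(s)\,ds:C^\infty(M)\to\mathcal D'(M).
\]
It is even in $t$ and satisfies
\begin{gather}
\p_t^2\dot C=-P\dot C-QC,\label{eq_ode}\\
2\dot C(t)C(s)+2C(t)\dot C(s)=\dot C(t+s)+\dot C(t-s).\label{eq_cos}
\end{gather}
Identity \eqref{eq_cos} follows for smooth $Q$ by differentiating the addition formula for the cosine, and in general by density. We measure the linearized data by
\[
\|Q\|_\obs=\sup|\langle\dot C(t)f,f'\rangle|,
\]
where $t\in[0,T]$ and $f,f'\in C_0^\infty(O_1)$ have $C^N$ norms at most one.

For a real vector field $Y$ put $X_Y=Y+\frac12\dv Y$. The commutator $[X_Y,P]$ is a perturbation with $a=\mathcal L_Yg^{-1}$, the Lie derivative of $g^{-1}$. It is the first variation of $P$ under diffeomorphisms generated by $Y$.

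We begin with a known controllability statement; the proof follows Dehman and Lebeau \cite{DL}. Let $\mathcal F=C_0^\infty((-T/2,T/2)\times O_1)$, and for $f\in\mathcal F$ let
\[
Wf=\int C(t)f(t)\,dt.
\]

\begin{lemma}\label{lem_control}
If {\bf (G)} holds, there is a continuous real linear map $J:C^\infty(M)\to\mathcal F$ with $WJ=I$.
\end{lemma}

\begin{proof}
Choose nonnegative functions $\beta\in C_0^\infty(-T/2,T/2)$ and $\vartheta\in C_0^\infty(O_1)$ that are positive on $[-\tau,\tau]$ and on $O_2$, respectively. Let $G=\int\beta(t)C(t)\vartheta C(t)\,dt$.

The operators $\int\beta(t)U(\pm t)\vartheta U(\pm t)\,dt$ are smoothing, because the time frequency does not vanish on the wave front sets of the integrands. By Egorov's theorem, $G$ is thus a pseudodifferential operator of order zero with principal symbol
\[
\frac14\int\beta(t)\big(\vartheta(\gamma(t))+\vartheta(\gamma(-t))\big)\,dt.
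\]
Here $\gamma$ is the unit speed geodesic determined by the point of $T^*M\setminus0$. This symbol is positive by {\bf (G)}.

The kernel of $G$ is therefore a finite dimensional space of smooth functions. It consists of those $y$ for which $\vartheta C(t)y=0$ whenever $\beta(t)>0$, so it is invariant under $P$. If it were nontrivial, it would contain an eigenfunction vanishing on $O_2$, contrary to elliptic unique continuation. Since $G$ is self-adjoint, it is invertible on $C^\infty(M)$. Set $Jy(t)=\beta(t)\vartheta C(t)G^{-1}y$.
\end{proof}

We use Tataru's theorem in the following global form \cite{Tat,KKL}. If $(\p_t^2+P)u=0$ on $\R\times M$ and $u=0$ on $(-\sigma,\sigma)\times\omega$, with $\omega$ open, then $u(0)=0$ on $\{\dist(\cdot,\omega)<\sigma\}$. Mollification in time extends this to distributional solutions.

\begin{proposition}\label{prop_inj}
Assume {\bf (G)}. Let $Q$ be a perturbation with distributional coefficients such that $\|Q\|_\obs=0$. Then $Q=[X_Y,P]$ for a real distributional vector field $Y$ that vanishes on $O_1$.
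\end{proposition}

\begin{proof}
\textbf{Step 1. The transplantation operator.} Let $\dot Wf=\int\dot C(t)f(t)\,dt$. By \eqref{eq_cos} and the hypothesis,
\begin{equation}\label{eq_skew}
\langle\dot Wf,Wf'\rangle+\langle Wf,\dot Wf'\rangle=0,\qquad f,f'\in\mathcal F.
\end{equation}
Since $W$ maps onto $C^\infty(M)$, it follows that $Wf=0$ implies $\dot Wf=0$. Hence the continuous real operator $X=\dot WJ:C^\infty(M)\to\mathcal D'(M)$ satisfies
\[
XWf=\dot Wf,\qquad f\in\mathcal F.
\]
By \eqref{eq_skew}, $X$ is skew-symmetric.

Letting $f$ tend to a Dirac mass at $t=0$ times $f_0\in C_0^\infty(O_1)$, we get $Xf_0=\dot C(0)f_0=0$. By skew-symmetry,
\begin{equation}\label{eq_XO}
(Xy)|_{O_1}=0,\qquad y\in C^\infty(M).
\end{equation}
Replacing $f$ by $\p_t^2f$ and using \eqref{eq_ode}, we get $-XPWf=-PXWf-QWf$, that is,
\begin{equation}\label{eq_comm}
[X,P]=Q.
\end{equation}
Consequently $XC(t)y-C(t)Xy$ and $\dot C(t)y$ solve the same wave equation with zero Cauchy data, and so
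\begin{equation}\label{eq_inter}
C(t)Xy=XC(t)y-\dot C(t)y.
\end{equation}

\textbf{Step 2. Locality.} Let $p\in O_1$, and suppose that $y\in C^\infty(M)$ vanishes on the geodesic ball $\mathbb B_\rho(p)$. By finite speed of propagation, $QC(s)y$ vanishes on $\mathbb B_{\rho-|s|}(p)$, and therefore $\dot C(t)y$ vanishes on $\mathbb B_{\rho-|t|}(p)$.

Take $\varepsilon>0$ so small that $\mathbb B_\varepsilon(p)\subset O_1$. By \eqref{eq_XO} and \eqref{eq_inter}, the free wave $C(t)Xy$ vanishes on $\mathbb B_\varepsilon(p)$ for $|t|<\rho-\varepsilon$. Tataru's theorem gives $Xy=0$ on $\mathbb B_{\rho-\varepsilon}(p)$. As $\varepsilon$ is arbitrary, $Xy=0$ on $\mathbb B_\rho(p)$.

It follows that the Schwartz kernel of $X$ vanishes near $(x_1,x_2)$ if $\dist(p,x_1)<\dist(p,x_2)$ for some $p\in O_1$. By skew-symmetry the same holds under the opposite inequality.

Suppose that $\dist(\cdot,x_1)$ and $\dist(\cdot,x_2)$ coincide on $O_1$. Choose $p\in O_1\setminus\{x_1,x_2\}$ at which this Lipschitz function is differentiable. Minimizing geodesics from $p$ to $x_1$ and to $x_2$ then have the same length and the same initial velocity, so $x_1=x_2$. Thus the kernel of $X$ is supported on the diagonal. By Schwartz's structure theorem, $X$ is a differential operator of some finite order $d$ with distributional coefficients.

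\textbf{Step 3. The order.} If $d\ge2$, the terms of order $d+1$ in \eqref{eq_comm} show that the principal symbol of $X$ is a distribution on $T^*M\setminus0$ that is invariant under the geodesic flow. It vanishes over $O_1$ by \eqref{eq_XO}, hence everywhere by {\bf (G)}. So $X$ has order at most one. Being real and skew-symmetric, it equals $X_Y$ for a real vector field $Y$. By \eqref{eq_XO}, $Y=0$ on $O_1$.
\end{proof}

\section{The backscattering estimate}\label{sec_high}

In this section $P$ ranges over a $C^\infty$-compact family $\mathcal P$ whose metrics satisfy {\bf (G)}. All constants are uniform on $\mathcal P$. For a symmetric tensor $a$, define the vector field
\[
(\mathcal G_ga)^k=\nabla_j\Big(a^{jk}-\frac1n(\tr_ga)\,g^{jk}\Big),
\]
where $\nabla$ is the Levi-Civita connection of $g$.

\begin{proposition}\label{prop_high}
There are $k\in\N$ and $C>0$ such that, for $P\in\mathcal P$ and every smooth perturbation $Q$ that vanishes on $O_1$,
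\[
\|Q\|_{-k}\le C\big(\|Q\|_\obs+\|\mathcal G_ga\|_{L^\infty}+\|Q\|_{-k-1}\big).
\]
\end{proposition}

We need some facts about wave packets. Fix $\rho_0$ smaller than the injectivity radii, and a radial function $\chi_0\in C_0^\infty(\{|y|<\rho_0\})$ equal to $1$ for $|y|\le\rho_0/2$. Let $r\ge1$, and let $(x,\zeta)\in T^*M$ have $|\zeta|$ in a fixed compact subset of $(0,\infty)$. A \emph{packet} at $(x,\zeta)$ is a function or tensor field of the form
\[
\chi_0(y)\,e^{ir\zeta\cdot y}F(\sqrt r\,y)+O(r^{-\infty}).
\]
Here $y$ denotes normal coordinates at $x$, and the remainder is measured in $C^\infty(M)$. The profile $F$ may depend on all parameters, but stays in a bounded subset of $\mathcal S(\R^n)$. The following properties are standard; see \cite{PU} and \cite[Chapter 4]{CR}.
\begin{itemize}
\item[(W1)] Other smooth coordinates centered at $x$ give the same class of packets.
\item[(W2)] Let $A$ be a classical pseudodifferential operator of order one and $\phi$ a packet at $(x,\zeta)$. Then $r^{-1}A\phi$ is a packet. If the principal symbol of $A$ vanishes to second order at $(x,\zeta)$, then $A\phi$ is a packet. Smoothing operators map packets to $O(r^{-\infty})$.
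\item[(W3)] For bounded $t$, the operator $U(t)$ maps packets at $(x,\zeta)$ to packets at the image of $(x,\zeta)$ under the Hamilton flow of $|\zeta|_g$.
\end{itemize}

For a function or tensor field $w$ and for $\xi\in T_x^*M$ with $|\xi|\ge1$, define
\[
\mathcal Vw(x,\xi)=|\xi|^{n/2}\int w(y)\,\chi_0(y)\,e^{i\xi\cdot y-|\xi||y|^2}\,dy,
\]
componentwise in normal coordinates at $x$. For a perturbation $Q$, put
\[
|\mathcal VQ|=|\mathcal Va|+|\xi|^{-2}|\mathcal Vb|,\qquad \mathcal N(\rho)=\sup_{x\in M,\ 1\le|\xi|\le\rho}|\mathcal VQ|(x,\xi).
\]
By Lemma~\ref{lem_gabor} in the Appendix, these quantities control the pairing of $a$ and $b$ with arbitrary packets.

The next lemma expresses what the data say about pairs of waves.

\begin{lemma}\label{lem_green}
Let $Q$ be smooth and vanish on $O_1$, and let $0\le t_1\le T/2$. Let $u,u'$ be smooth solutions of $(\p_t^2+P)u=0$. Suppose that the Cauchy data of $u$ at $-t_1$ and of $u'$ at $t_1$ are compactly supported in $O_1$, with $C^{N+2}$ norms at most $A$. Then
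\[
\Big|\int_{-t_1}^{t_1}\langle Qu,u'\rangle\,dt\Big|\le CA^2\|Q\|_\obs.
\]
\end{lemma}

\begin{proof}
Let $(f_0,f_1)$ be the Cauchy data of $u$ at $-t_1$. Let $\dot u$ solve $(\p_t^2+P)\dot u=-Qu$ with zero Cauchy data at $-t_1$. By Green's formula the integral equals $\langle\dot u,\p_tu'\rangle-\langle\p_t\dot u,u'\rangle$ at time $t_1$.

Put $\dot S(t)=\int_0^t\dot C(s)\,ds$. Differentiating $\p_tC=-SP$ in the direction $Q$ gives $\p_t\dot C=-\dot SP-SQ$. Since $Qf_0=0$,
\[
\dot u(t_1)=\dot C(2t_1)f_0+\dot S(2t_1)f_1,\qquad \p_t\dot u(t_1)=-\dot S(2t_1)Pf_0+\dot C(2t_1)f_1.
\]
The claim follows from the definition of $\|Q\|_\obs$.
\end{proof}

Fix $t_0\in(0,\rho_0/10)$ so small that the $3t_0$-neighborhood of $O_2$ lies in $O_1$. We identify vectors and covectors by means of $g$. Let $\dist(x,O_2)\ge t_0$, let $\omega$ be a unit vector at $x$, and let $\gamma$ be the geodesic with $\dot\gamma(0)=\omega$. Let $t_1\in[t_0,\tau]$ be the first positive time at which $\gamma(t)$ or $\gamma(-t)$ belongs to $\overline{O_2}$. For $\eta\perp\omega$ with $|\eta|\le1/2$, set
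\[
\sigma=\sqrt{1-|\eta|^2},\qquad \zeta_\pm=\eta\pm\sigma\omega.
\]
Let $(x_\pm(t),\zeta_\pm(t))$ be the orbits of the geodesic flow through $(x,\zeta_\pm)$. When $x_-(t)$ is close to $x_+(t)$, we compare covectors in normal coordinates at $x_+(t)$.

\begin{lemma}\label{lem_geom}
There are $e,\theta>0$ such that the following holds whenever $|\eta|\le\theta$. If $t_0\le|t|\le t_1$ and $\dist(x_+(t),x_-(t))\le e$, then
\begin{equation}\label{eq_gap}
2e\le|\zeta_+(t)-\zeta_-(t)|\le2-2e.
\end{equation}
Moreover,
\begin{equation}\label{eq_transv}
\int_{t_0\le|t|\le t_1}\frac{dt}{1+r\dist(x_+(t),x_-(t))^2}\le Cr^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that \eqref{eq_gap} fails along a sequence with $e=\theta\to0$. In the limit $\eta=0$, so that $x_\pm(s)=\gamma(\pm s)$. We obtain a metric in $\mathcal P$, a geodesic $\gamma$ and a time $t\ge t_0$ such that $\gamma$ avoids $O_2$ on $[-t,t]$ and
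\[
\gamma(t)=\gamma(-t),\qquad \dot\gamma(t)=\pm\dot\gamma(-t).
\]
With the minus sign, the geodesics $\gamma(s)$ and $\gamma(-s)$ coincide, which is impossible at $s=0$. With the plus sign, $\gamma$ has period $2t$ and never meets $O_2$, contrary to {\bf (G)}. This proves \eqref{eq_gap}, and we may decrease $e$ and $\theta$ freely.

At a time when the distance is at most $e$, the relative velocity of $x_\pm$ is at least $e$ in a chart, and the accelerations are bounded. On an interval of fixed length around that time, the distance at time $s$ is therefore at least $c|s-s_*|$ for some $s_*$. A bounded number of such intervals covers all these times. Elsewhere the integrand is $O(r^{-1})$. This gives \eqref{eq_transv}.
\end{proof}

We decrease $\theta$ so that two further conditions hold for $|\eta|\le\theta$. First, $x_\pm(t)$ stays within $t_0$ of $\gamma(\pm t)$ for $|t|\le\tau$. Second,
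\begin{equation}\label{eq_sigma}
(1-e/2)/\sigma\le1-e/4.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop_high}]
Let $\xi=|\xi|\omega\in T_x^*M$ with $|\xi|\ge2$. We write $\mathcal R$ for any quantity bounded by $C_L|\xi|^{-L}\|Q\|_{-L}$ for every $L$. Our goal is the inequality
\begin{equation}\label{eq_key}
\begin{aligned}
|\mathcal VQ|(x,\xi)\le C_0\Big(&|\xi|^{N_1}\|Q\|_\obs+\|\mathcal G_ga\|_{L^\infty}\\
&+|\xi|^{-1/2}\mathcal N(2|\xi|)+\mathcal N\big((1-e/4)|\xi|\big)\Big)+\mathcal R,
\end{aligned}
\end{equation}
with $N_1=2N+n+6$.

If $\dist(x,O_2)<t_0$, then $Q$ vanishes on a ball of fixed size around $x$, and the left side is $\mathcal R$. So let $\dist(x,O_2)\ge t_0$. Since $a$ and $b$ are real, $|\mathcal VQ|$ is even in $\xi$. We may thus assume that $\gamma(-t_1)\in\overline{O_2}$.

\textbf{Step 1. Two waves.} Let $\eta\perp\omega$ with $|\eta|\le\theta$, and put $r=|\xi|/(2\sigma)$. Then $r(\zeta_+-\zeta_-)=\xi$. Define
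\[
F(z)=\exp\Big(-\sigma|z|^2-\frac{\sigma\,(z\cdot\eta)^2}{\sigma^2-|\eta|^2}\Big),\qquad z\in\R^n.
\]
A Gaussian integration in $s$ gives
\begin{equation}\label{eq_gauss}
\int_\R F(z-s\zeta_+)F(z-s\zeta_-)\,ds=c\,e^{-2\sigma|z|^2}.
\end{equation}
Here and below in this proof, $c$ denotes quantities bounded above and below by positive constants. Let
\[
u_\pm(t)=U(t)\big(\chi_0(y)\,e^{ir\zeta_\pm\cdot y}F(\sqrt r\,y)\big).
\]

By (W2) and (W3), $u_\pm$ solves the wave equation modulo $O(r^{-\infty})$, and $u_\pm(t)$ and $r^{-1}\p_tu_\pm(t)$ are packets at $(x_\pm(t),\zeta_\pm(t))$. The points $x_+(-t_1)$ and $x_-(t_1)$ lie within $t_0$ of $O_2$. Cutting off the Cauchy data at these times changes $u_\pm$ by $O(r^{-\infty})$ and makes Lemma~\ref{lem_green} applicable with $A=Cr^{N+3}$. Hence
\begin{equation}\label{eq_total}
\Big|\int_{-t_1}^{t_1}\langle Qu_+,u_-\rangle\,dt\Big|\le Cr^{2N+6}\|Q\|_\obs+\mathcal R.
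\end{equation}

\textbf{Step 2. The central meeting.} For $|t|\le t_0$ we have $x_\pm(t)=t\zeta_\pm$ and $\zeta_\pm(t)=\zeta_\pm$ in normal coordinates at $x$. Write
\[
\chi_0u_\pm=e^{ir(\zeta_\pm\cdot y-t)}F_{\pm,t}\big(\sqrt r(y-t\zeta_\pm)\big).
\]
By (W1) and (W3), $F_{\pm,t}$ is bounded in $\mathcal S$.

By Hamilton's equations, the symbol $|\zeta|_{g(y)}-\zeta_\pm\cdot\zeta$ vanishes to second order at $(t\zeta_\pm,\zeta_\pm)$. So (W2) shows that $(\p_t+\zeta_\pm\cdot\p_y)(\chi_0u_\pm)$ is a packet. Its profile is $\p_tF_{\pm,t}$. Therefore $F_{\pm,t}=F+O(|t|)$ in $\mathcal S$.

Substitute $t=s/\sqrt r$ and $z=\sqrt r\,y$. Since $|\zeta_+-\zeta_-|\ge1$, the Schwartz seminorms of $F_{+,t}(z-s\zeta_+)\overline{F_{-,t}(z-s\zeta_-)}$ decay rapidly in $s$. With $\Psi=\chi_0(y)e^{i\xi\cdot y-|\xi||y|^2}$, formula \eqref{eq_gauss} now gives
\begin{align*}
\int_{-t_0}^{t_0}u_+\overline{u_-}\,dt&=c\,r^{-1/2}\big(\Psi+r^{-1/2}\phi\big),\\
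\int_{-t_0}^{t_0}du_+\otimes d\overline{u_-}\,dt&=c\,r^{3/2}\big(\zeta_+\otimes\zeta_-\,\Psi+r^{-1/2}\phi'\big).
\end{align*}
The constant $c$ is the same in both lines, and $\phi,\phi'$ are packets at $(x,\zeta_+-\zeta_-)$. We pair these with $b$ and $a$, note that $d\mu=c(1+O(|y|))\,dy$, and apply Lemma~\ref{lem_gabor}. This yields
\begin{equation}\label{eq_center}
\int_{-t_0}^{t_0}\langle Qu_+,u_-\rangle\,dt=c\,r^{\frac{3-n}2}\Big(\mathcal Va(\zeta_+,\zeta_-)+r^{-2}\mathcal Vb+O\big(r^{-1/2}\mathcal N(2|\xi|)\big)\Big)+\mathcal R,
\end{equation}
where $\mathcal Va$ and $\mathcal Vb$ are evaluated at $(x,\xi)$.

\textbf{Step 3. All other meetings.} Let $t_0\le|t|\le t_1$ and $d(t)=\dist(x_+(t),x_-(t))$. If $d(t)>e$, then $u_+\overline{u_-}$ and $du_+\otimes d\overline{u_-}$ are $O(r^{-\infty})$. If $d(t)\le e$, then by (W1) and the lower bound in \eqref{eq_gap},
\[
(1+rd(t)^2)\,u_+\overline{u_-}\qquad\text{and}\qquad r^{-2}(1+rd(t)^2)\,du_+\otimes d\overline{u_-}
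\]
are packets at $(x_+(t),\zeta_+(t)-\zeta_-(t))$. Lemma~\ref{lem_gabor} and the upper bound in \eqref{eq_gap} give
\[
|\langle Qu_+(t),u_-(t)\rangle|\le\frac{Cr^{2-n/2}}{1+rd(t)^2}\,\mathcal N\big((2-e)r\big)+\mathcal R.
\]
By \eqref{eq_sigma} we have $(2-e)r\le(1-e/4)|\xi|$. Integrating with the help of \eqref{eq_transv},
\begin{equation}\label{eq_far}
\int_{t_0\le|t|\le t_1}|\langle Qu_+,u_-\rangle|\,dt\le Cr^{\frac{3-n}2}\mathcal N\big((1-e/4)|\xi|\big)+\mathcal R.
\end{equation}

\textbf{Step 4. Linear algebra.} Call a quantity \emph{admissible} if it is bounded by an expression of the form on the right of \eqref{eq_key}. By \eqref{eq_total}, \eqref{eq_center} and \eqref{eq_far},
\[
\mathcal Va(\zeta_+,\zeta_-)+r^{-2}\mathcal Vb=\mathcal Va(\eta,\eta)+\sigma^2\big(4|\xi|^{-2}\mathcal Vb-\mathcal Va(\omega,\omega)\big)
\]
is admissible. The choice $\eta=0$ shows that the last bracket is admissible. Taking $|\eta|=\theta$ and polarizing, we see that the restriction of $\mathcal Va$ to $\omega^\perp\times\omega^\perp$ is admissible.

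An integration by parts and Lemma~\ref{lem_gabor} give
\[
|\xi|^{-1}\mathcal V(\mathcal G_ga)=-i\Big((\mathcal Va)\omega-\frac1n(\tr\mathcal Va)\,\omega\Big)+O\big(|\xi|^{-1/2}\mathcal N(2|\xi|)\big)+\mathcal R.
\]
The left side is at most $C\|\mathcal G_ga\|_{L^\infty}$. The components orthogonal to $\omega$ show that $\mathcal Va(\omega,\eta)$ is admissible for unit $\eta\perp\omega$. The component along $\omega$ shows that $(1-1/n)\mathcal Va(\omega,\omega)$ is admissible. Hence $\mathcal Va$ and $|\xi|^{-2}\mathcal Vb$ are admissible, which proves \eqref{eq_key}.

\textbf{Step 5. Absorption.} Choose an integer $\kappa\ge N_1$ with $C_0(1-e/4)^\kappa\le1/4$, and then $\rho\ge2$ with $C_02^\kappa\rho^{-1/2}\le1/4$. Put $k=\kappa+n$ and
\[
\mathcal N_*=\sup_{|\xi|\ge1}|\xi|^{-\kappa}|\mathcal VQ|(x,\xi).
\]
This is finite because $Q$ is smooth. For $|\xi|\le\rho$ we have $|\mathcal VQ|\le C\|Q\|_{-k-1}$. For $|\xi|\ge\rho$, the two terms containing $\mathcal N$ in \eqref{eq_key} contribute at most $\frac12|\xi|^\kappa\mathcal N_*$. Therefore
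\begin{equation}\label{eq_Nstar}
\mathcal N_*\le C\big(\|Q\|_\obs+\|\mathcal G_ga\|_{L^\infty}+\|Q\|_{-k-1}\big).
\end{equation}

Finally, let $\chi$ be a cutoff in a coordinate chart, let $\beta\in C_0^\infty(\R^n)$ have integral one, and let $r=|\xi|$ be large. Then
\[
\chi(y)e^{i\xi\cdot y}=r^{n/2}\int\chi(y)e^{i\xi\cdot y}\beta\big(\sqrt r(y-x)\big)\,dx
\]
is $r^{n/2}$ times an integral of packets over a bounded set. By Lemma~\ref{lem_gabor},
\[
|\widehat{\chi a}(\xi)|+\langle\xi\rangle^{-2}|\widehat{\chi b}(\xi)|\le C\langle\xi\rangle^\kappa\big(\mathcal N_*+\|Q\|_{-k-1}\big),
\]
and this bound is trivial for bounded $\xi$. Thus $\|Q\|_{-k}\le C(\mathcal N_*+\|Q\|_{-k-1})$, and \eqref{eq_Nstar} completes the proof.
\end{proof}

\section{Proofs of Theorems~\ref{thm_main} and~\ref{thm_DN}}\label{sec_proofs}

We use the classical fact that a conformal diffeomorphism of a connected manifold of dimension $n\ge2$ is the identity if it is the identity on a nonempty open set. Likewise, a conformal Killing field that vanishes on a nonempty open set is zero.

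\subsection{Proof of Theorem~\ref{thm_main}}

Since $\delta_N$ decreases with $N$, we may assume that $N\ge4$. Suppose that one of the two assertions is false. Then there are pairs $m_{1,j}\in\mathcal M_1$, $m_{2,j}\in\mathcal M$, agreeing on $O$, such that with $\delta_j=\delta_N(m_{1,j},m_{2,j})$,
\begin{equation}\label{eq_contra}
\|\Phi^*m_{2,j}-m_{1,j}\|_{C^l}>j\,\delta_j^\nu
\end{equation}
for all diffeomorphisms $\Phi$ that are the identity on $K$. For the second assertion, each pair is conformal and \eqref{eq_contra} holds for $\Phi=\Id$. We refer to this as the \emph{conformal case}.

Taking $\Phi=\Id$ shows that $\delta_j\to0$. Along a subsequence, $m_{1,j}\to m_0\in\mathcal M_1$ and $m_{2,j}\to m_0'$ in $C^\infty$. The limits agree on $O$ and have the same data. By Lemma~\ref{lem_unique}, $m_0=\Theta^*m_0'$ for a diffeomorphism $\Theta$ that is the identity on $O$. In the conformal case $\Theta$ is conformal, so $\Theta=\Id$. Replacing $m_{2,j}$ by $\Theta^*m_{2,j}$, we may assume that both sequences tend to $m_0$.

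We adopt the notation of Section~\ref{sec_inj} for $m_0$, whose operator is $P_0$. Let $P_j$ and $\widetilde P_j$ be the operators of $m_{1,j}$ and $m_{2,j}$, and write $g_j$ for the metric of $m_{1,j}$. After discarding finitely many terms, Proposition~\ref{prop_high} applies to $\mathcal P=\{P_0,P_1,P_2,\dots\}$. Let $k$ be the integer it provides.

A diffeomorphism $\Phi$ acts unitarily on $L^2(M,d\mu)$ by $f\mapsto(\Phi^*d\mu/d\mu)^{1/2}f\circ\Phi$. Conjugation by this map takes the operator $P$ of a medium $m$ to the operator $\Phi^*P$ of $\Phi^*m$.

\textbf{Step 1. The gauge.} Fix $\chi\in C_0^\infty(O_1)$ with $\chi\ge0$ and $\chi\not\equiv0$. On vector fields, let
\[
\mathcal A_gY=\mathcal G_g(\mathcal L_Yg^{-1})+\chi Y.
\]
This operator is elliptic, with principal symbol $Y\mapsto|\xi|^2Y+(1-2/n)(\xi\cdot Y)\xi$. It is self-adjoint, and
\[
\int\langle\mathcal A_gY,Y\rangle_g\,dV_g=\int\Big(\frac12\big|(\mathcal L_Yg^{-1})^\circ\big|^2+\chi|Y|^2\Big)dV_g,
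\]
where $\circ$ denotes the trace-free part. Its kernel consists of conformal Killing fields that vanish on an open set. So $\mathcal A_g$ is invertible on $C^\infty$ and on $\mathcal D'$.

Let $\Phi_Y(x)=\exp_xY(x)$, using the metric $g_0$. Consider the equation
\begin{equation}\label{eq_gauge}
\mathcal G_{g_j}\big((\Phi_Y^*g_{2,j})^{-1}-g_j^{-1}\big)+\chi Y=0.
\end{equation}
At the limit metrics, its linearization at $Y=0$ is $\mathcal A_{g_0}$. The implicit function theorem gives, for large $j$, a locally unique solution $Y_j$, with $Y_j\to0$ in $C^{2,1/2}$. Since \eqref{eq_gauge} is a quasilinear elliptic system, Schauder estimates give $Y_j\to0$ in $C^\infty$. In the conformal case $Y_j=0$ by uniqueness.

Choose an open set $D$ with smooth boundary such that $O_1\Subset D\Subset O$ and every component of $D$ meets $O_1$. Choose $\chi_1\in C_0^\infty(D)$ equal to $1$ near $\overline{O_1}$. Define
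\begin{gather*}
\Phi_j=\Phi_{Y_j},\qquad \Psi_j=\Phi_{\chi_1Y_j},\\
R_j=\Phi_j^*\widetilde P_j-P_j,\qquad R_j'=\Psi_j^*P_j-P_j,\qquad Q_j=R_j-R_j'.
\end{gather*}
For large $j$ we have $\Phi_j(\overline D)\subset O$, where $\widetilde P_j=P_j$. As $\Phi_j=\Psi_j$ near $\overline{O_1}$, the perturbation $Q_j$ vanishes on $O_1$. Let
\[
e_j=\|R_j\|_{-k}+\|Y_j\|_{H^{1-k}(D)},
\]
where $H^s(D)$ denotes the space of restrictions to $D$. Then $e_j\to0$.

\textbf{Step 2. Nonlinear errors.} The coefficients of $R_j$ and the fields $Y_j$ are bounded in $C^\infty$. By interpolation, for all $s\in\N$ and $\nu'<1$,
\begin{equation}\label{eq_interp}
\|R_j\|_{C^s}+\|Y_j\|_{C^s(\overline D)}\le C_{s,\nu'}\,e_j^{\nu'}.
\end{equation}
For large $j$, the diffeomorphism $\Phi_j\circ\Psi_j^{-1}$ is the identity on $K$, and in the conformal case it is $\Id$. With this choice of $\Phi$, the left side of \eqref{eq_contra} is at most $Ce_j^\nu$. Hence $e_j>0$ and $\delta_j=o(e_j)$.

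By \eqref{eq_interp} with $\nu'>1/2$, all quadratic terms are $o(e_j)$. In particular, in every $C^s$ norm of the coefficients,
\begin{equation}\label{eq_lin}
R_j'=[X_{\chi_1Y_j},P_j]+o(e_j)\ \text{ on }M,\qquad R_j=[X_{Y_j},P_j]+o(e_j)\ \text{ on }D.
\end{equation}

Functions supported in $O_1$ have the same push-forward under $\Phi_j$ and $\Psi_j$, and it is supported in $O$. So the data of $P_j+R_j$ and of $P_j+R_j'$ on $O_1$ differ by $O(\delta_j)$. Two applications of Duhamel's formula give, for $R=R_j$ or $R=R_j'$,
\[
\big|\big\langle\big(\cos(t\sqrt{P_j+R})-\cos(t\sqrt{P_j})-\dot C(t)\big)f,f'\big\rangle\big|\le C\|R\|_{C^3}^2\|f\|_{H^4}\|f'\|_{L^2}.
\]
Here $\dot C$ is the derivative at $P_j$ in the direction $R$. Therefore, with respect to the background $P_j$,
\begin{equation}\label{eq_obs}
\|Q_j\|_\obs=o(e_j).
\end{equation}

\textbf{Step 3. Compactness.} By \eqref{eq_gauge} and \eqref{eq_lin}, $\mathcal A_{g_j}Y_j=o(e_j)$ in every $C^s(\overline D)$. Interior elliptic estimates give, for all $s$,
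\[
\|\chi_1Y_j\|_{C^s}+\|R_j'\|_{C^s}\le C_s\|Y_j\|_{H^{-k}(D)}+o(e_j).
\]
By \eqref{eq_gauge}, the same bound holds for the $L^\infty$ norm of $\mathcal G_{g_j}$ applied to the leading coefficient of $Q_j$. Proposition~\ref{prop_high} and \eqref{eq_obs} now yield
\begin{equation}\label{eq_R}
\|R_j\|_{-k}\le C\big(\|R_j\|_{-k-1}+\|Y_j\|_{H^{-k}(D)}\big)+o(e_j).
\end{equation}

We also use Korn's inequality in the form
\[
\|Y\|_{H^{1-k}(D)}\le C\big(\|\mathcal L_Yg_j^{-1}\|_{H^{-k}(D)}+\|Y\|_{H^{-k}(D)}\big).
\]
To prove it, recall that $\nabla^2Y$ is a linear combination of $\nabla\mathcal L_Yg_j^{-1}$ and of curvature terms times $Y$. Then apply twice the lemma of J.-L.~Lions,
\[
\|w\|_{H^{s+1}(D)}\le C\big(\|\nabla w\|_{H^s(D)}+\|w\|_{H^s(D)}\big),
\]
which holds for all integers $s$; see \cite{AG}. Together with \eqref{eq_lin} and \eqref{eq_R}, Korn's inequality gives
\[
e_j\le C\big(\|R_j\|_{-k-1}+\|Y_j\|_{H^{-k}(D)}\big)
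\]
for large $j$. By Rellich's theorem, a subsequence of $(R_j,Y_j)/e_j$ converges in the norm on the right to a limit $(R,Y)\ne(0,0)$.

\textbf{Step 4. The limit.} Let $a$ be the leading coefficient of $R$. Passing to the limit in \eqref{eq_gauge} and \eqref{eq_lin}, we obtain
\begin{equation}\label{eq_limit}
\mathcal G_{g_0}a+\chi Y=0\ \text{ on }M,\qquad R=[X_Y,P_0]\ \text{ on }D.
\end{equation}
Moreover, $Q_j/e_j$ converges in distributions to $Q=R-[X_{\chi_1Y},P_0]$. Smooth waves for $P_j$ converge in $C^\infty$ to the corresponding waves for $P_0$. So \eqref{eq_obs} gives $\|Q\|_\obs=0$ for the background $P_0$.

By Proposition~\ref{prop_inj}, $Q=[X_{Y'},P_0]$ with $Y'=0$ on $O_1$. Thus $R=[X_Z,P_0]$, where $Z=Y'+\chi_1Y$ agrees with $Y$ on $O_1$. The first equation in \eqref{eq_limit} becomes $\mathcal A_{g_0}Z=0$. Hence $Z=0$, so $R=0$ and $Y=0$ on $O_1$.

The second equation in \eqref{eq_limit} now shows that $Y$ is a Killing field on $D$. It vanishes on an open subset of each component, so $Y=0$. This contradicts $(R,Y)\ne(0,0)$ and completes the proof. \qed

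\subsection{Proof of Theorem~\ref{thm_DN}}

Place $\overline\Omega$ inside a large flat torus $M$, and let $O=M\setminus\overline\Omega$. With $g=c^{-2}dx^2$ we have
\[
c^{\frac{n-2}2}(-c^2\Delta)c^{-\frac{n-2}2}=-\Delta_g+V_c,
\]
where $V_c$ is smooth, real, and zero on $O$. The media $m_c=(g,V_c)$ satisfy {\bf (H)}. They are mutually conformal and agree on $O$, and their data are those of $\p_t^2-c^2\Delta$.

Let $f,f'\in C_0^\infty(O)$ and $t\in[0,T]$. Let $u_i$ solve $\p_s^2u_i=c_i^2\Delta u_i$ on $M$ with Cauchy data $(f,0)$ at $s=0$. Let $w$ solve the equation with speed $c_2$ and Cauchy data $(0,-f')$ at $s=t$. On $\overline\Omega$, the wave $u_1$ vanishes near $s=0$ and $w$ vanishes near $s=t$.

Define $\hat u$ to be $u_1$ on $O$. In $\Omega$, let $\hat u$ be the solution with speed $c_2$, zero initial data, and boundary values $u_1$. Then $\hat u-u_2$ has zero Cauchy data. It solves the equation with speed $c_2$, with a source on $\p\Omega$ given by the jump $\pm(\Lambda_{c_1}-\Lambda_{c_2})u_1$ of the normal derivative. Green's formula gives
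\[
\Big|\int_O(u_1-u_2)(t)f'\,dx\Big|=\Big|\int_0^t\int_{\p\Omega}\big((\Lambda_{c_1}-\Lambda_{c_2})u_1\big)\,w\,dS\,ds\Big|.
\]
Extend the boundary values of $w$ by zero for $s>t$. By energy estimates and Sobolev embedding, the $C^N$ norms of $u_1$ and $w$ are bounded by the $C^{N+n+1}$ norms of $f$ and $f'$. Hence
\[
\delta_{N+n+1}(m_{c_1},m_{c_2})\le C\|\Lambda_{c_1}-\Lambda_{c_2}\|_N.
\]
The conformal case of Theorem~\ref{thm_main} completes the proof. \qed

\appendix

\section{Auxiliary results for the proof of Theorem~\ref{thm_main}}

The first lemma is a form of the inversion formula for the Gaussian wave packet transform. The notation is that of Section~\ref{sec_high}.

\begin{lemma}\label{lem_gabor}
Let $e>0$, let $\phi$ be a packet at $(x,\zeta)$, and let $w$ be a smooth tensor field of the dual type. For every $L\in\N$,
\[
\Big|\int w\cdot\phi\,d\mu\Big|\le Cr^{-n/2}\sup_{x'\in M,\ 1\le|\xi'|\le(|\zeta|+e)r}|\mathcal Vw(x',\xi')|+C_Lr^{-L}\|w\|_{H^{-L}}.
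\]
The constants depend on the bounds for the packet, and $C$ does not depend on $L$.
\end{lemma}

\begin{proof}
We treat scalars. For tensors one argues componentwise, since the change of frame only adds to the error in \eqref{eq_shift} below.

Use normal coordinates $y$ at $x$, and put $z=\sqrt r\,y$. For $|X|+|\Xi|\le r^{1/4}$, let $x'=X/\sqrt r$ and $\xi'=r\zeta+\sqrt r\,\Xi$. Let $\Psi_{x',\xi'}$ be the function for which
\[
\int w\,\Psi_{x',\xi'}\,d\mu=|\xi'|^{-n/2}\mathcal Vw(x',\xi').
\]
Normal coordinates at $x'$ equal $y-x'$ up to terms of third order in $(y,x')$. Taylor's formula therefore gives
\begin{equation}\label{eq_shift}
\Psi_{x',\xi'}=c_x\,e^{ir\zeta\cdot(y-x')}\Big(e^{i\Xi\cdot(z-X)-|\zeta||z-X|^2}+r^{-1/2}E_{X,\Xi}(z)\Big).
\end{equation}
Here $c_x$ is bounded above and below by positive constants, and each Schwartz seminorm of $E_{X,\Xi}$ is bounded by a polynomial in $(X,\Xi)$.

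The profile of $\phi$ has the expansion
\[
F(z)=\int h(X,\Xi)\,e^{i\Xi\cdot(z-X)-|\zeta||z-X|^2}\,dX\,d\Xi,
\]
where $h$ is a multiple of the Gaussian windowed Fourier transform of $F$. In particular, $h$ is bounded in $\mathcal S(\R^{2n})$. Restricting the integral to $|X|+|\Xi|\le r^{1/4}$ costs $O(r^{-\infty})$. By \eqref{eq_shift},
\[
\phi=\int_{|X|+|\Xi|\le r^{1/4}}\tilde h(X,\Xi)\,\Psi_{x',\xi'}\,dX\,d\Xi+r^{-1/2}\phi_1,
\]
where $\|\tilde h\|_{L^1}\le C$ and $\phi_1$ is again a packet at $(x,\zeta)$.

We repeat this decomposition with $\phi_1$, and so on, for $4L$ steps in all. The last remainder is $O(r^{-L})$ in $H^L$. All frequencies that occur satisfy $\big||\xi'|-r|\zeta|\big|\le Cr^{3/4}$. For $r\ge r_L$ they lie in the stated range, and the $L^1$ norms of all coefficients add up to at most $C+C_Lr^{-1/2}\le2C$. For $r\le r_L$ the estimate follows from its last term alone.
\end{proof}

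We quote the following uniqueness theorem; see \cite[Theorem 1.1]{SS}, and \cite{BK,HLOS} for $V=0$. Suppose that two media $m,m'$ agree on a ball $\omega\subset M$ and have the same source-to-solution map on $(0,\infty)\times\omega$. Then $m=\Theta^*m'$ for a diffeomorphism $\Theta$ that is the identity on $\omega$. The second lemma reduces finite time data to this case.

\begin{lemma}\label{lem_unique}
Let $m=(g,V)$ and $m'=(g',V')$ agree on $O$, and let $(O,T)$ satisfy GCC for $g$. If $\delta_N(m,m')=0$, then $m=\Theta^*m'$ for a diffeomorphism $\Theta$ that is the identity on $O$.
\end{lemma}

\begin{proof}
For $f\in C_0^\infty((-T/2,T/2)\times O)$, let
\[
Wf=\int C_m(t)f(t)\,dt,\qquad W'f=\int C_{m'}(t)f(t)\,dt.
\]
By the addition formula for the cosine and the equality of the data,
\[
\|Wf\|_{L^2(dV_g)}=\|W'f\|_{L^2(dV_{g'})}.
\]
By Lemma~\ref{lem_control}, $W$ maps onto $C^\infty(M)$. So $\mathcal TWf=W'f$ defines an isometry $\mathcal T:L^2(dV_g)\to L^2(dV_{g'})$.

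As in Step 1 of the proof of Proposition~\ref{prop_inj}, $\mathcal T$ fixes $C_0^\infty(O)$ and intertwines the two operators on $C^\infty(M)$. It therefore maps eigenfunctions to eigenfunctions with the same eigenvalue, and $\mathcal TC_m(t)=C_{m'}(t)\mathcal T$ for all $t\in\R$. It follows that the data agree for all times. The quoted theorem provides $\Theta$, equal to the identity on a ball $\omega\subset O$.

The operators $\mathcal T$ and $(\Theta^{-1})^*$ agree on the waves $C_m(t)f$ with $f\in C_0^\infty(\omega)$. These waves span a dense subspace, by unique continuation for eigenfunctions. Hence $(\Theta^{-1})^*=\mathcal T$ fixes $C_0^\infty(O)$, and $\Theta$ is the identity on $O$.
\end{proof}

\end{document}
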